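\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[body={15cm,22cm},centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{theor}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Lc}{\mathcal L}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\operatorname{D}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\lgl}{\lvert\log\lambda\rvert}
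\newcommand{\step}[2]{\medskip\noindent\textit{Step} #1. #2\\}

\title{On the steady-state viscosity of Brownian suspensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The homogenization theory of Einstein's viscosity formula takes the statistics of the suspended particles as given. In a steady shear experiment, these statistics are selected by the flow. We treat this coupled problem for Brownian hard spheres in a three-dimensional Stokes fluid, with the exact many-body hydrodynamic interactions and no separation assumption. Under any applied shear stress the spheres never collide and reach a statistical steady state. At fixed small volume fraction $\varphi$, the zero-shear viscosity of this state stays bounded as the number of particles diverges, and it equals $1+\frac52\varphi+b\varphi^2+o(\varphi^2)$, where $b$ is the coefficient predicted by Batchelor in 1977. We also identify the flow-induced microstructure responsible for the Brownian part of $b$. The main step is a volume-independent bound on the viscous dissipation needed to redistribute hard spheres.

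\medskip\noindent
{\sc MSC-class:} 76T20; 76D07; 60K35; 60J60; 82C70.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{General overview}

\subsection{Historical context}
Einstein~\cite{Ein} predicted that rigid spheres filling a small volume fraction $\varphi$ multiply the viscosity of a fluid by $1+\frac52\varphi$. The next term depends on the distribution of pairs of particles. Batchelor and Green~\cite{BG} computed it for a given distribution. They also observed that in steady simple shear the deterministic motion does not select a distribution, because some two-sphere trajectories are closed.

This indeterminacy disappears for particles that diffuse, such as the sugar molecules to which Einstein applied his formula. Batchelor~\cite{Bat} argued that a weak shear then distorts the equilibrium pair distribution in proportion to the shear rate, and that the distortion carries a stress of its own. He arrived at
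\begin{equation}\label{eq:Bat}
\eta\,=\,1+\tfrac52\varphi+b\varphi^2+o(\varphi^2),
\end{equation}
with $b\approx6.2$. Later evaluations of the same two-sphere problem give $b\approx5.92$, of which $5.00$ comes from particles frozen in equilibrium and $0.92$ from the distortion~\cite{BBV}. The steady viscosity thus differs from the frozen one even at vanishing shear rate. Batchelor's argument closes the many-particle Smoluchowski equation at the level of pairs. Our purpose is to derive~\eqref{eq:Bat} from the many-particle dynamics.

\subsection{Mathematical formulation and objectives}
Duerinckx and Gloria~\cite[Section~1.2.1]{DG} distinguish two problems: to find the statistical steady state of the moving particles, and to homogenize the Stokes equations for a given law of the particles. They single out the first as open. The second is well understood. See~\cite{DG1} for homogenization, \cite{DG,GVHo} for Einstein's formula, \cite{DG,GV,GVH} for its corrections, and~\cite{DG2} for the analogous theory of sedimentation.

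Less is known when the particles move. H\"ofer and Schubert~\cite{HS} obtain Einstein's correction on finite time intervals, for well-separated particles whose volume fraction vanishes as their number grows. In~\cite{HLM}, a Brownian stress is derived for a simplified dilute model of rotating particles. The recent work~\cite{OLX} encloses, conditionally, the third-order term of the formal expansion without hydrodynamic interactions. We are not aware of an earlier proof that the steady viscosity at fixed $\varphi$ is even bounded in the number of particles.

\subsubsection{The sheared suspension}
The radius of the spheres, the viscosity of the fluid and the thermal energy are set to $1$. Let $Ax:=x_2e_1$, and let $E$ be the symmetric part of $A$, so that $|E|^2=\frac12$. We use the periodic cell of Lees and Edwards~\cite{LE}: for $L\ge20$ and a strain $\gamma\in\R$,
\[\T_\gamma:=\R^3/L(\Id+\gamma A)\Z^3,\qquad\Omega_\gamma:=\big\{X=(x_1,\ldots,x_N)\in\T_\gamma^N:|x_i-x_j|>2~\text{for }i\ne j\big\}.\]
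The intensity is $\lambda:=NL^{-3}$ and the volume fraction is $\varphi:=\lambda|B|$. Since $\T_{\gamma+1}=\T_\gamma$, the state space is
\[\Omega:=\{(\gamma,X):\gamma\in\R/\Z,~X\in\Omega_\gamma\},\]
taken modulo common translations of the particles. It is an open subset of a compact real-analytic manifold, and we assume it to be nonempty. The equilibrium measure $\Pm$ is the normalized measure $d\gamma\,dX$ on $\Omega$, with expectation $\E$.

A \emph{flow} at a state $(\gamma,X)$ is a field $u\in H^1_{\rm loc}(\R^3)^3$ such that
\[\Div u=0,\qquad\D(u)=0~\text{in each }B(x_i),\qquad u-\dot\gamma Ax~\text{is periodic for some }\dot\gamma=\dot\gamma(u)\in\R.\]
It changes a function $G$ of the state at the rate $dG(u):=\dot\gamma\,\partial_\gamma G+\sum_iu(x_i)\cdot\nabla_iG$, computed with any lift of the $x_i$ to $\R^3$. We set
\begin{equation}\label{eq:mob}
|dG|^2\,:=\,\sup_{u\text{ flow}}\Big(2\,dG(u)-2\int_{\T_\gamma}|\D(u)|^2\Big),
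\end{equation}
and write $\langle dF,dG\rangle$ for the associated bilinear form. The maximizer is the Stokes flow around torque-free spheres subject to the forces $\nabla_iG$, with the force $\partial_\gamma G$ acting on the strain. Hence~\eqref{eq:mob} is the exact mobility of the suspension. It is a smooth positive definite form on $\Omega$, as one sees by transporting the variational problem with volume-preserving diffeomorphisms. Jensen's inequality gives $|d\gamma|^2\le L^{-3}$.

Under an applied shear stress $\sigma$, the state $q_t=(\gamma_t,X_t)$ is the diffusion whose generator $\Lc_\sigma$ is given by
\begin{equation}\label{eq:gen}
-\E[F\Lc_\sigma G]\,=\,\Bc_\sigma(F,G)\,:=\,\E\langle dF,dG\rangle-\sigma L^3\,\E\big[F\langle d\gamma,dG\rangle\big],\qquad F\in C_c^\infty(\Omega).
\end{equation}
This is Brownian dynamics with hydrodynamic interactions~\cite{BB,EM}, in which the strain is one more degree of freedom, driven by the force $\sigma L^3$. We lift $\gamma_t$ continuously to $\R$. In the absence of particles, its mean velocity would be $\sigma$. We denote by $H^1$ the space of $g\in H^1_{\rm loc}(\Omega)$ with $\E[g^2+|dg|^2]<\infty$.

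\subsubsection{The two-sphere problem}
The disturbance of the shear flow by one sphere is
\[\psi:=\curl\big(\alpha(|x|)\,x\times Ex\big),\qquad\alpha(s):=\tfrac13~\text{ for }s\le1,\qquad\alpha(s):=\tfrac56s^{-3}-\tfrac12s^{-5}~\text{ for }s\ge1.\]
Let $O:=\{r\in\R^3:|r|>2\}$, and let $\Vc$ be the space of divergence-free $w\in L^6(\R^3)^3$ with $\nabla w\in L^2$. For $r\in O$, put $u_r:=Ax+\psi(\cdot-\frac r2)+\psi(\cdot+\frac r2)$ and $[v]_r:=v(\frac r2)-v(-\frac r2)$. The cost of a relative velocity $\xi\in\R^3$ is
\[J(r,\xi):=\min\Big\{\int_{\R^3}|\D(w)|^2:w\in\Vc,~\D(u_r+w)=0\text{ in }B(\pm\tfrac r2),~[u_r+w]_r=\xi\Big\}.\]
This is a quadratic polynomial in $\xi$, which we write as
\begin{equation}\label{eq:J}
J(r,\xi)=J_0(r)+\tfrac12(\xi-W_0(r))\cdot M(r)^{-1}(\xi-W_0(r)).
\end{equation}
Here $W_0$ is the relative velocity of two free spheres in the shear flow, and $M$ is their relative mobility. Let $\Hc$ be the completion of $C_c^\infty(O)$ for the norm $\|\zeta\|_M^2:=\int_O\nabla\zeta\cdot M\nabla\zeta$. Batchelor's equation for the distortion of the pair distribution is
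\begin{equation}\label{eq:chi}
\Div(M\nabla\chi)=\Div W_0\quad\text{in }O,\qquad\chi\in\Hc,
\end{equation}
and his coefficient, written as a dissipation, is
\begin{equation}\label{eq:b}
b:=\tfrac52+|B|^{-2}\bar J,\qquad\bar J:=\int_OJ_0+\tfrac12\|\chi\|_M^2.
\end{equation}
Lemma~\ref{lem:pair} shows that $\chi$ and $b$ are well defined. The term $\frac12\|\chi\|_M^2$ is the Brownian contribution. The rest of $b$ is the Batchelor--Green coefficient for frozen spheres.

\subsection{Main results}
The first result provides the steady state. It needs no diluteness.

\begin{theor}[Steady state]\label{th:steady}
For all $N,L$ and $\sigma\in\R$, the following hold.
\begin{enumerate}[(i)]
\item From any initial state, the diffusion almost surely stays in $\Omega$ for all times.
\item If $q_0$ has law $\Pm$, the law of $q_t$ converges in total variation to a steady state $f_\sigma\Pm$. Moreover, $\gamma_t/t$ converges in probability to a limit that depends only on the connected component of $q_0$ in $\Omega$. We denote the expectation of this limit by $v(\sigma)$.
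\item The maps $\sigma\mapsto f_\sigma\in H^1$ and $v$ are differentiable at $0$, with $v(0)=0$ and
\begin{equation}\label{eq:var}
v'(0)=L^3\min_{g\in H^1}\E|d\gamma+dg|^2,\qquad f':=\partial_\sigma f_\sigma|_{\sigma=0}=-L^3g_*,
\end{equation}
where $g_*$ is the minimizer with mean zero on each component.
\end{enumerate}
\end{theor}

The \emph{zero-shear viscosity} is the limiting ratio of the stress to the steady shear rate,
\[\eta_N(\varphi):=1/v'(0)\in[1,\infty],\]
where $L$ is now determined by $N$ and $\varphi$. Our main result is the following.

\begin{theor}[Einstein--Batchelor formula]\label{th:main}
With $b$ defined in~\eqref{eq:b},
\[\lim_{\varphi\downarrow0}\,\limsup_{N\uparrow\infty}\,\varphi^{-2}\big|\eta_N(\varphi)-\big(1+\tfrac52\varphi+b\varphi^2\big)\big|=0.\]
In particular, $\limsup_N\eta_N(\varphi)<\infty$ for every sufficiently small $\varphi$.
\end{theor}

The limits are taken in the order $t\uparrow\infty$, $\sigma\to0$, $N\uparrow\infty$, $\varphi\downarrow0$. The last result describes the steady state itself, and shows that the formula is unchanged if $N\uparrow\infty$ is taken before $t\uparrow\infty$.

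\begin{theor}[Microstructure and relaxation]\label{th:micro}$ $
\begin{enumerate}[(i)]
\item For even $\zeta\in C_c^\infty(O)$, the function $F_\zeta:=\sum_{i<j}\zeta(x_i-x_j)$ satisfies
\[\limsup_{\varphi\downarrow0}\,\limsup_{N\uparrow\infty}\,\frac2{\lambda^2L^3}\,\E|d(f'-F_\zeta)|^2\,\le\,\|\chi-\zeta\|_M^2.\]
\item Let $\Gamma_N(t)$ be the derivative at $\sigma=0$ of the expectation of $\gamma_t-\gamma_0$, when $q_0$ has law~$\Pm$. For all $\e>0$ there are $t_\e,\varphi_\e>0$ such that, for $\varphi\le\varphi_\e$ and all sufficiently large $N$,
\[0\,\le\,\frac{\Gamma_N(t)}t-\frac1{\eta_N(\varphi)}\,\le\,\e\varphi^2\qquad\text{for all }t\ge t_\e.\]
\end{enumerate}
\end{theor}

Since $\zeta$ can be arbitrarily close to $\chi$, item~(i) justifies Batchelor's ansatz $f_\sigma\approx1+\sigma\sum_{i<j}\chi(x_i-x_j)$ in the norm of the entropy production. The limitations of these results are listed in Section~\ref{sec:concl}.

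\subsection{Roadmap to the main results}

\subsubsection{The steady state --- Section~\ref{sec:steady}}
Lubrication makes the mobility degenerate at contact. This gives the contact set zero capacity, so there are no collisions. The boundary of $\Omega$ may have complicated singularities, and we use their resolution to prove a Sobolev inequality. Formula~\eqref{eq:var} then follows as in the classical theory of reversible diffusions~\cite{KV,Spo}.

\subsubsection{Redistribution of particles --- Section~\ref{sec:redis}}
Any trial function in~\eqref{eq:var} bounds $\eta_N$ from below. An upper bound is harder. By Thomson's principle, it calls for a flow that shears the cell and preserves the hard-sphere measure. An explicit flow leaves a divergence in configuration space, and we must bound the dissipation needed to cancel it. No uniform spectral gap is available, since the number of particles is conserved and spheres can cage one another.

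We first cancel the divergence by relocations of single particles, using the Markov chain of~\cite{KMM}. We then realize a relocation by an actual flow, which opens a slab through the neighboring spheres, slides the particle, and closes the slab. The resulting sum over length scales converges in dimension three. Moving-particle estimates~\cite{KL} and the use of transience~\cite{LY} come from the theory of lattice gases. The slab construction and the second-difference estimate for the chain are what make them available here.

\subsubsection{The dilute expansion --- Section~\ref{sec:dilute}}
A polarization identity in the spirit of Hashin and Shtrikman~\cite{HSh} removes the long-range part of the dissipation. What remains is a square of size $\varphi^2$, so errors enter quadratically. Matching bounds then follow from two-sphere trial fields. A variational comparison with few-particle problems is also the method of~\cite[Section~2]{DG} for the frozen first-order formula.

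\subsection*{Notation}
\begin{enumerate}[$\bullet$]
\item $\D(u)$ is the symmetrized gradient, $B_s(x)$ is a ball, $B(x)=B_1(x)$, $B_s=B_s(0)$, $B=B_1$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. On the torus, $|x|$ is the distance to $0$.
\item For nearby particles, $\delta_{ij}:=|x_i-x_j|-2$ is the gap, $n_{ij}$ the direction of $x_i-x_j$, and $m_{ij}$ the midpoint. Differences of positions and velocities refer to nearest lifts.
\item A set of points is \emph{$s$-connected} if any two of them are joined within the set by steps of length at most $s$. An \emph{$s$-cluster} is a maximal $s$-connected set. A point is \emph{free} for a configuration if it lies at distance $>2$ from all its particles.
\item $\mu_\gamma$ is the uniform probability on $\Omega_\gamma$, with associated $\E_\gamma,\Var_\gamma,\Cov_\gamma$. A function is \emph{symmetric} if it is invariant under relabeling and common translations.
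\item From Section~\ref{sec:redis} on, $\lambda$ is small, $N$ is large depending on $\lambda$, and the constants in $\lesssim$ do not depend on $\lambda,N,\gamma$. We write $o(\lambda^2)$ for a quantity $h$ with $\lambda^{-2}\limsup_N\sup_\gamma|h|\to0$ as $\lambda\downarrow0$, and $O(L^{-\infty})$ for one that decays faster than any power of $L$ at fixed $\lambda$.
\item We set $\kappa(x):=\langle x\rangle^{-3}(1+\lambda|x|)^{-1}$. Then $\kappa(x+y)\lesssim\langle y\rangle^4\kappa(x)$, and for every hard-sphere configuration $\int\kappa+\sum_i\kappa(x-x_i)\lesssim\lgl$.
\end{enumerate}

\section{The steady state}\label{sec:steady}

\subsection{Preliminary lemmas}
We use the following form of the classical lubrication estimates, cf.~\cite{HK,Sta}. A proof is given in Appendix~\ref{app}.

\begin{lem}[Lubrication]\label{lem:lub}
The following hold with absolute constants.
\begin{enumerate}[(i)]
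\item If $\delta_{ij}\le1$, every flow satisfies $|(u(x_i)-u(x_j))\cdot n_{ij}|^2\lesssim\delta_{ij}\int_{B_4(m_{ij})}|\D(u)|^2$.
\item Given $\dot\gamma$ and velocities $U_1,\ldots,U_N$, there is a flow with $\dot\gamma(u)=\dot\gamma$, $u(x_i)=U_i$, and
\[\int_{\T_\gamma}|\D(u)|^2\lesssim L^3\dot\gamma^2+\sum_i|U_i-\dot\gamma Ax_i|^2+\sum_{\delta_{ij}<1}\Big(\frac{|U_{ij}\cdot n_{ij}|^2}{\delta_{ij}}+|U_{ij}|^2\log\frac2{\delta_{ij}}\Big),\]
where $U_{ij}:=U_i-U_j$. If $\dot\gamma=0$, it is supported in the balls $B_2(x_i)$ with $U_i\ne0$.
\end{enumerate}
The same holds, with $\dot\gamma=0$, for finitely many spheres in $\R^3$.
\end{lem}

In the rest of this section, constants may depend on $N$ and $L$.

\begin{lem}[Energy space]\label{lem:sob}
The space $C_c^\infty(\Omega)$ is dense in $H^1$. Moreover, $H^1$ embeds continuously in $L^p(\Pm)$ for some $p>2$, and hence compactly in $L^2(\Pm)$.
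\end{lem}

\begin{proof}
We treat the two assertions in turn.

\step1{Density.}
Lemma~\ref{lem:lub}(i) means that $|d\delta_{ij}|^2\lesssim\delta_{ij}$. The compactly supported functions
\begin{equation}\label{eq:cut}
\theta_k:=\prod_{i<j}\min\Big\{1,\frac{(\log(k^2\delta_{ij}))_+}{\log k}\Big\}
\end{equation}
therefore satisfy $\theta_k\to1$ and $\E|d\theta_k|^2\lesssim1/\log k$. It suffices to truncate an element of $H^1$, multiply it by $\theta_k$, and mollify.

\step2{Sobolev inequality.}
We work near a point of $\partial\Omega$. Let $Q$ be the product of the analytic functions $Q_{ij}:=|x_i-x_j|^2-4$ that vanish there. We use Hironaka's theorem~\cite{Hir} in the form of~\cite[Theorem~2.3]{Wat}: some neighborhood of the point is the image of a proper analytic map $\pi$, which is a diffeomorphism over $\{Q\ne0\}$, such that in suitable local coordinates $y\in(-1,1)^m$ both $Q\circ\pi$ and $\det d\pi$ are monomials times nonvanishing analytic functions.

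Each factor $Q_{ij}\circ\pi$ then has the same form. By compactness, it is enough to consider one orthant $(0,1)^m$ mapped into $\Omega$, on which $\Pm$ is comparable to a measure $y^\beta dy$. Put $w:=\sum_ly_l^{-1/2}$. The monomial form gives $|\partial_k\delta_{ij}|^2/\delta_{ij}\lesssim1/y_k$ and $\log(2/\delta_{ij})\lesssim w$.

Let $g\in C_c^\infty(\Omega)$, and let $h$ be the product of $g\circ\pi$ with a cutoff supported in $(-1,1)^m$. Lemma~\ref{lem:lub}(ii), applied to the tangent vector $\partial_k\pi$, yields
\[|\partial_kh|\lesssim(y_k^{-1}+w)^{\frac12}\,\mathsf g,\qquad\mathsf g:=(|g|+|dg|)\circ\pi.\]
Integration by parts in $y_k$ gives
\[\int h^2y_k^{-\frac12}y^\beta\lesssim\int|h||\partial_kh|\,y_k^{\frac12}y^\beta\lesssim\int|h|\,w^{\frac12}\mathsf g\,y^\beta.\]
Summing over $k$, we get $\int h^2w\,y^\beta\lesssim\|g\|_{H^1}^2$.

Next, let $Y:=\prod_ly_l$. For $K$ large, $Y^Kh$ is controlled by $\|g\|_{H^1}$ in the unweighted space $H^1((0,1)^m)$, and so in $L^s(dy)$ for some $s>2$. As $w\ge Y^{-1/(2m)}$, we have $y^\beta\le(wy^\beta)^{1-t}Y^{Kst}$ for small $t>0$. H\"older's inequality then bounds $h$ in $L^p(y^\beta dy)$ with $p=2(1-t)+st>2$. Compactness follows from this bound and Rellich's theorem on compact subsets of $\Omega$.
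\end{proof}

\subsection{Proof of Theorem~\ref{th:steady}}
For $\sigma=0$, the cutoffs~\eqref{eq:cut} show that the Dirichlet form is recurrent, and therefore conservative~\cite[Theorem~1.6.3 and Lemma~1.6.5]{FOT}. The survival probability thus equals $1$ almost everywhere, and everywhere by parabolic regularity. Since $|d\gamma|$ is bounded, Girsanov's theorem extends this to all $\sigma$, which proves~(i).

By Lemma~\ref{lem:sob}, $\Omega$ has finitely many components, and Poincar\'e's inequality holds on each of them. Fix a component $\Omega'$. The Fredholm alternative applies to $\Bc_\sigma$ on $H^1(\Omega')$. As $\Bc_\sigma(\cdot,1)=0$, there is $f\ne0$ with $\Bc_\sigma(f,\cdot)=0$. By density of $C_c^\infty$, the form $\Bc_\sigma$ generates the transition semigroup, so the signed measure $f\Pm$ is invariant. Its positive and negative parts are then invariant too.

By ellipticity, the transition probabilities have positive densities on $\Omega'$. Doob's theorem~\cite{KS} states that in this situation an invariant probability is unique and attracts all initial laws in total variation. Hence $f$ is unique up to a factor and has a sign. We call it $f_\sigma$ after normalizing by $\E[f_\sigma\one_{\Omega'}]=\Pm[\Omega']$. It is bounded by Moser's iteration, which only needs Lemma~\ref{lem:sob} and the bound on $|d\gamma|$.

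Let $v_{\Omega'}:=-\Bc_\sigma(f_\sigma\one_{\Omega'},\gamma)/\Pm[\Omega']$. The Fredholm alternative provides $g\in H^1(\Omega')$, smooth by ellipticity, with $\Lc_\sigma(\gamma+g)=v_{\Omega'}$. In the steady state, $\gamma_t+g(q_t)-tv_{\Omega'}$ is a martingale with expected bracket $O(t)$, because $f_\sigma$ is bounded. So $\gamma_t/t\to v_{\Omega'}$ in probability. The same holds for the initial law $\Pm$ by absolute continuity. This proves~(ii), with
\[v(\sigma)=\sigma L^3\,\E[f_\sigma|d\gamma|^2]-\E\langle df_\sigma,d\gamma\rangle.\]

For small $\sigma$, Poincar\'e's inequality allows us to solve $\Bc_\sigma(f_\sigma,\cdot)=0$ by a Neumann series. We find $f_\sigma=1+\sigma f'+O(\sigma^2)$ in $H^1$, where $\E\langle df',dG\rangle=L^3\E\langle d\gamma,dG\rangle$ for all $G\in H^1$. Hence $f'=-L^3g_*$ and $v'(0)=L^3\E\langle d\gamma+dg_*,d\gamma\rangle=L^3\E|d\gamma+dg_*|^2$.\qed

\section{Redistribution of particles}\label{sec:redis}

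\subsection{Main result}
In this section $\gamma$ is fixed. For a smooth symmetric function $G$ on $\Omega_\gamma$, define $|dG|_0$ as in~\eqref{eq:mob}, with the supremum restricted to periodic flows, that is, to $\dot\gamma=0$. The maximizer $v_X$ satisfies
\begin{equation}\label{eq:riesz}
dG(u)=2\int\D(v_X):\D(u)~~\text{for all periodic flows }u,\qquad|dG|_0^2=2\int|\D(v_X)|^2.
\end{equation}
We set
\[\Nc(G):=\big(\E_\gamma|dG|_0^2\big)^{\frac12}+L^{-10}\|G\|_\infty.\]
The last term accounts for very large clusters, which may be jammed.

For a symmetric function $f$, let $[f]_1:=\sup|f(\omega,y)-f(\omega,y')|$, where $\omega$ is a configuration of $N-1$ particles and $y,y'$ are free. For a configuration $\xi$ of $N-2$ particles, define the second difference
\[\Delta f:=f(\xi,z,y)-f(\xi,z',y)-f(\xi,z,y')+f(\xi,z',y'),\]
whenever the four configurations belong to $\Omega_\gamma$. We write $\Sigma\kappa$ for the sum of $\kappa(a-a')$ over $a\in\{z,z'\}$ and $a'\in\{y,y'\}$.

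\begin{prop}[Cost of redistribution]\label{prop:H-1}
Let $S$ be bounded and symmetric. Assume that, for some $K>0$ and $0<\e\le\lambda^{1/2}$,
\[[S]_1\le K,\qquad|\Delta S|\le K\,\Sigma\kappa,\qquad\Var_\gamma S\le K^2\e^2N.\]
Then, for all bounded smooth symmetric $G$,
\begin{equation}\label{eq:H-1}
|\Cov_\gamma(S,G)|\lesssim K\lgl\,\lambda^{\frac13}\e^{\frac14}N^{\frac12}\Nc(G).
\end{equation}
Every such $G$ also satisfies
\begin{equation}\label{eq:weakP}
\Var_\gamma G\lesssim L^{\frac52}\|G\|_\infty\,\Nc(G).
\end{equation}
\end{prop}

\subsection{Preliminary lemmas}
We first recall standard properties of dilute hard spheres. Let $\rho_k$ be the $k$-point density of $\mu_\gamma$, and let $Z_n(\gamma)$ be the volume of the set of hard-sphere configurations of $n$ particles in $\T_\gamma$.

\begin{lem}[Equilibrium]\label{lem:eq}$ $
\begin{enumerate}[(i)]
\item We have $\rho_k\le(2\lambda)^k$ and $\rho_2(r)=\lambda^2(1+O(\lambda))\one_{|r|>2}$. The expected number of sets of $n$ particles that form an $s$-connected set with a given point is at most $(Cs^3\lambda)^n$. The upper bounds also hold with fewer than $N$ particles.
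\item We have $Z_N(\gamma)/Z_N(0)=1+O(L^{-\infty})$. For $|r|\le L/20$, the value $\rho_2(r)$ is independent of $\gamma$ up to $O(L^{-\infty})$.
\end{enumerate}
\end{lem}

\begin{proof}
The free points fill a fraction $1-O(\lambda)$ of the torus. The conditional density of a particle given the others is thus at most $2L^{-3}$, and $a_n:=Z_n/(L^3Z_{n-1})=1-O(\lambda)$ for $n\le N$. This bounds $\rho_k$, and counting spanning trees bounds the number of connected sets. For $|r|>2$, $\rho_2(r)$ is $N(N-1)Z_{N-2}/Z_N$ times the probability that $0$ and $r$ are free for $N-2$ particles. This proves~(i).

For~(ii), expand $\prod_{i<j}(1-\one_{|x_i-x_j|\le2})$ as a sum over graphs, and isolate the component of the last particle:
\[a_n=1+\sum_{k=2}^n\binom{n-1}{k-1}\frac{\zeta_k}{a_{n-1}\cdots a_{n-k+1}}.\]
Here $\zeta_k$ is the average over $\T_\gamma^k$ of the sum over connected graphs. Penrose's inequality~\cite{Pen} bounds the modulus of this sum by the number of spanning trees of the overlap graph. Hence $\binom{n-1}{k-1}|\zeta_k|\le(C\lambda)^{k-1}$. For $k\le L/10$, a connected configuration lifts isometrically to $\R^3$, so $\zeta_k$ does not depend on $\gamma$. The number $\epsilon:=\max_n|a_n(\gamma)-a_n(0)|$ therefore satisfies $\epsilon\le\frac12\epsilon+O(L^{-\infty})$, which gives the claim on $Z_N$.

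For $\rho_2(r)$, treat $\{0,r\}$ as one fixed vertex and isolate its component. This gives a series with the same geometric bound. Its first $L/20$ terms depend on $\gamma$ only through the $a_n$.
\end{proof}

Next, consider the Markov operator
\[Pf(X):=\frac1N\sum_m\fint_{\T_\gamma}f(X^{m,w})\,dw,\]
where $X^{m,w}$ is obtained by moving $x_m$ to $w$ if this creates no overlap, and equals $X$ otherwise. It is self-adjoint on $L^2(\mu_\gamma)$. Item~(i) below is the coupling argument of~\cite{KMM}. We write $\one_\omega(y)$ for the indicator that $y$ is free for $\omega$, and $\E_\omega$ for the equilibrium expectation with $N-1$ particles.

\begin{lem}[Relocation chain]\label{lem:chain}$ $
\begin{enumerate}[(i)]
\item Every bounded symmetric $f$ satisfies
\[\Var_\gamma f\le2N\,\E_\gamma[f(f-Pf)]\simeq N\,\E_\omega\fint\!\!\fint\one_\omega(y)\one_\omega(y')|f(\omega,y)-f(\omega,y')|^2dy\,dy'.\]
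The same holds with $N-1$ particles.
\item For $S$ as in Proposition~\ref{prop:H-1}, the centered solution of $N(f-Pf)=S-\E_\gamma S$ satisfies $[f]_1\le2K$ and $|\Delta f|\lesssim K(\Sigma\kappa+L^{-3}\lgl)$.
\end{enumerate}
\end{lem}

\begin{proof}
We show that $P$ contracts first and second differences.

\step1{First differences.}
Apply the same move to $(\omega,y)$ and $(\omega,y')$. A move of a particle of $\omega$ leaves a difference at most $[f]_1$, unless $w\in B_2(y)\cup B_2(y')$, in which case the difference is at most $2[f]_1$. A move of the last particle cancels the difference whenever $w$ is free for $\omega$. Therefore
\begin{equation}\label{eq:contr1}
[Pf]_1\le\tfrac1N(N-1+C\lambda)[f]_1\le(1-\tfrac1{2N})[f]_1.
\end{equation}
Any two configurations are joined by $2N$ relocations, through a third one that avoids both. So the oscillation of $P^kf$ is $O((1-\frac1{2N})^k)$, and the spectral theorem gives~(i). Since $f=\frac1N\sum_{k\ge0}P^k(S-\E_\gamma S)$ in~(ii), we also get $[f]_1\le2K$.

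\step2{Second differences.}
Let $\tilde\kappa:=\kappa+C_0L^{-3}\lgl$, with $C_0$ large. Call a second difference \emph{distant} if $\{z,z'\}$ and $\{y,y'\}$ are at distance $>4$. Let $[f]_2$ be the best constant in $|\Delta f|\le[f]_2\,\Sigma\tilde\kappa$ over distant differences. It is finite for bounded $f$. All second differences then satisfy
\[|\Delta f|\le[f]_*\,\Sigma\tilde\kappa,\qquad[f]_*:=[f]_2+C[f]_1.\]
Apply the same move to the four configurations of a distant difference.

Suppose first that $x_m\in\xi$ is moved. If the move is accepted in all four configurations or in none, the result is at most $[f]_2\Sigma\tilde\kappa$. Otherwise $w$ is within distance $2$ of exactly one of $z,z',y,y'$, say $z$. The result is then $\Delta f$ plus a second difference with respect to the pairs $\{x_m,w\}$ and $\{y,y'\}$. After averaging over $w$ and summing over $m$, these additional terms contribute at most
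\[C[f]_*\Big(\lambda\,\Sigma\tilde\kappa+L^{-3}\sup_a\sum_m\tilde\kappa(x_m-a)\Big)\le C(\lambda+C_0^{-1})[f]_*\,\Sigma\tilde\kappa.\]

Suppose next that the particle at $z$ or $z'$ is moved. The result vanishes if $w$ is free for $\xi$, $y$ and $y'$. It is a first difference if $w$ is blocked by only one of $y,y'$ and not by $\xi$, and it equals $\Delta f$ otherwise. Its average is thus at most $C\lambda[f]_2\Sigma\tilde\kappa+CL^{-3}[f]_1$. The particle at $y$ or $y'$ is treated likewise.

Altogether, for $C_0$ large and $\lambda$ small,
\[[Pf]_2\le(1-\tfrac1N)[f]_2+\tfrac CN[f]_1.\]
Iterating this with~\eqref{eq:contr1} and summing the series for $f$, we obtain $[f]_2\lesssim K$.
\end{proof}

\subsection{Moving a particle through the suspension}
Let $\nu$ be the law of $(\omega,y)$, where $\omega$ is an equilibrium configuration of $N-1$ particles and $y$ is an independent uniform point of $\T_\gamma$. Then $\mu_\gamma$ is $\nu$ conditioned on $y$ being free, an event of probability at least $\frac12$.

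\begin{lem}[Moving-particle estimate]\label{lem:move}
Every bounded smooth symmetric $G$ has a bounded extension $\bar G(\omega,y)$ to all $y\in\T_\gamma$ such that, for all $a\in\R^3$,
\[\|\bar G(\omega,y+a)-\bar G(\omega,y)\|_{L^{24/13}(\nu)}\lesssim\langle a\rangle N^{-\frac12}\Nc(G).\]
\end{lem}

\begin{proof}
Let $k(y)$ be the least integer $k\ge0$ for which $y+5ke_3$ is free. Set $\bar G(\omega,y):=G(\omega,y+5k(y)e_3)$ if $k(y)\le\sqrt L$, and $\bar G(\omega,y):=0$ otherwise. By the triangle inequality we may assume $|a|\le1$. Write $\partial_a\bar G$ for the difference to be estimated.

Let $\Cc$ be the set of particles of $\omega$ in the $20$-cluster of $y$, and let $n:=\sharp\Cc$. By Lemma~\ref{lem:eq}, the event $n>\sqrt L$ contributes $O(L^{-\infty})\|G\|_\infty$. We now assume $n\le\sqrt L$ and lift the cluster to $\R^3$.

\step1{Construction of a path.}
The blocked points $y+5le_3$, $l<k(y)$, are blocked by distinct particles, which all lie in $\Cc$. So $k:=k(y)\le n$, and likewise $k':=k(y+a)\le n$. Consider the polygonal line with vertices
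\[y+5ke_3,\qquad y,\qquad y+a,\qquad y+a+5k'e_3.\]
It stays within distance $7$ of $\Cc\cup\{y\}$. It lies in a plane through $y$ whose unit normal $e$ can be chosen depending only on $a$. We define a path $(X_s)_{0\le s\le3}$, starting with the $N$th particle at the first vertex, in three stages at constant speed:
\begin{enumerate}[---]
\item translate each particle of $\Cc$ by $\pm3e$, away from the plane;
\item move the $N$th particle along the polygonal line;
\item translate the particles of $\Cc$ back.
\end{enumerate}
The particles outside $\Cc$ remain far from all moving ones. In the first stage, no distance within $\Cc\cup\{x_N\}$ decreases. The same is true of the third stage run backwards. In the second stage, $x_N$ stays at distance at least $3$ from all other particles. So the path lies in $\Omega_\gamma$, and $\partial_a\bar G=G(X_3)-G(X_0)$.

Let $\delta_*$ be the minimum of $1$ and of the gaps within $\Cc\cup\{x_N\}$ at $s=0$ and $s=3$. Lemma~\ref{lem:lub}(ii) realizes the path by periodic flows $u_s$, supported in the ball $B^s$ of radius $C(n+1)$ around $x_N(s)$. In the first and third stages the gaps vary monotonically at bounded speed, so that $\int\one_{\delta<1}\dot\delta^2/\delta\,ds\lesssim\log(2/\delta_*)$. Hence
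\[\int_0^3\!\int|\D(u_s)|^2\,ds\lesssim(n+1)^2\log(2/\delta_*),\]
and~\eqref{eq:riesz} gives
\begin{equation}\label{eq:path}
|\partial_a\bar G|^2\lesssim(n+1)^2\log(2/\delta_*)\int_0^3\!\int_{B^s}|\D(v_{X_s})|^2\,ds.
\end{equation}

\step2{Averaging over paths.}
Fix $s$ and $n$. Once $k$, $k'$, the labels in $\Cc$ and the signs are given, the map $(\omega,y)\mapsto X_s$ is a translation of $\T_\gamma^N$. In the configuration $X_s$, the set $\Cc\cup\{x_N\}$ is $50$-connected. The graph of particles at distance at most $50$ has bounded degree, so at most $C^{n+1}$ choices of these data are compatible with a given $X_s$. Moreover, the density of $\nu$ is at most $1/Z_N$. Changing variables, we get
\[\E_\nu\Big[\one_{\sharp\Cc=n}\int_{B^s}|\D(v_{X_s})|^2\Big]\le C^{n+1}\,\E_\gamma\int_{B_{C(n+1)}(x_N)}|\D(v_X)|^2\le\frac{C^{n+1}}N\,\E_\gamma|dG|_0^2.\]
The last inequality uses symmetry and the fact that a ball of radius $C(n+1)$ contains $O((n+1)^3)$ particles.

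By Lemma~\ref{lem:eq}, we have $\nu[\sharp\Cc=n]\le(C\lambda)^n$ and $\nu[\sharp\Cc=n,\,\delta_*<t]\lesssim(n+1)^3t$ for $t\le1$. Apply H\"older's inequality to~\eqref{eq:path}, with $\frac{13}{24}=\frac12+\frac1{48}+\frac1{48}$:
\[\|\one_{\sharp\Cc=n}\,\partial_a\bar G\|_{L^{24/13}(\nu)}\le C^{n+1}\lambda^{\frac n{48}}N^{-\frac12}\Nc(G).\]
For small $\lambda$ this is summable over $n$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:H-1}}
By Lemmas~\ref{lem:chain}(i) and~\ref{lem:move}, we have $\Var_\gamma G\lesssim N\|G\|_\infty\,LN^{-1/2}\Nc(G)$. This gives~\eqref{eq:weakP}.

For~\eqref{eq:H-1}, take $K=1$, let $f$ be as in Lemma~\ref{lem:chain}(ii), and set
\[h(\omega,y):=\one_\omega(y)\fint\one_\omega(y')\big(f(\omega,y)-f(\omega,y')\big)\,dy'.\]
Then $\int h(\omega,y)\,dy=0$ and $S-\E_\gamma S=\sum_mh(X\setminus x_m,x_m)$. By symmetry,
\begin{equation}\label{eq:covh}
|\Cov_\gamma(S,G)|\le2N\,\big|\E_\nu[h\bar G]\big|.
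\end{equation}

\step1{Estimates on $h$.}
We have $|h|\le2$. The spectral gap in Lemma~\ref{lem:chain}(i) gives
\[\|h\|_{L^2(\nu)}^2\lesssim\E_\gamma[f(f-Pf)]=N^{-1}\Cov_\gamma(f,S)\le2N^{-1}\Var_\gamma S\le2\e^2.\]
Now let $\omega=(\xi,z)$ and $\omega'=(\xi,z')$. We use the bound on $\Delta f$ when $y,y'$ are free for both configurations, and the bound on $[f]_1$ when one of them lies in $B_2(z)\cup B_2(z')$. This yields
\[\int|h(\omega,y)-h(\omega',y)|\,dy\lesssim\lgl.\]
By Lemma~\ref{lem:chain}(i), each Fourier coefficient $\int h(\omega,y)e^{-ik\cdot y}dy$ thus has variance $\lesssim N\lgl^2$. It vanishes for $k=0$, and it is centered for $k\ne0$ by translation invariance. Let $H_t$ be the heat semigroup in the variable $y$. Plancherel's identity gives
\[\|H_th\|_{L^2(\nu)}^2\lesssim L^{-6}N\lgl^2\sum_{k\ne0}e^{-2t|k|^2}\lesssim\lambda\lgl^2t^{-\frac32}.\]
Interpolating with the uniform bound, we obtain
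\begin{equation}\label{eq:Hth}
\|H_th\|_{L^{24/11}(\nu)}\lesssim\lgl\min\{\e,\lambda^{\frac12}t^{-\frac34}\}^{\frac{11}{12}}.
\end{equation}

\step2{Summation over scales.}
Lemma~\ref{lem:move} implies $\|(1-H_t)\bar G\|_{L^{24/13}(\nu)}\lesssim t^{1/2}N^{-1/2}\Nc(G)$ for $t\ge1$. Since $h$ has mean zero in $y$,
\[\E_\nu[h\bar G]=\E_\nu\big[h\,(1-H_1)\bar G\big]+\sum_{t=1,2,4,\ldots}\E_\nu\big[(H_th)\,(1-H_t)\bar G\big].\]
We estimate each term by H\"older's inequality and~\eqref{eq:Hth}. As $\frac34\cdot\frac{11}{12}>\frac12$, the series converges. It is dominated by the scale $t=(\lambda/\e^2)^{2/3}\ge1$, at which $t^{1/2}\e^{11/12}=\lambda^{1/3}\e^{1/4}$. Together with~\eqref{eq:covh}, this proves~\eqref{eq:H-1}.\qed

\section{Dilute expansion of the steady viscosity}\label{sec:dilute}

\subsection{Main results}
We abbreviate Einstein's value by $\eta_1:=1+\frac52\varphi$ and prove two matching bounds.

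\begin{prop}[Trial functions]\label{prop:low}
For all even $\zeta\in C_c^\infty(O)$,
\[L^{-3}\,\E\big|\eta_1L^3d\gamma-dF_\zeta\big|^2\le\eta_1-b\varphi^2+\tfrac12\lambda^2\|\chi-\zeta\|_M^2+o(\lambda^2).\]
\end{prop}

\begin{prop}[Upper bound]\label{prop:up}
We have $\eta_N(\varphi)\le\eta_1+b\varphi^2+o(\lambda^2)$.
\end{prop}

\subsection{Preliminary lemmas}
We need two ways of localizing a divergence-free field $v$.

\smallskip\noindent\emph{Flattening.}
Let $v$ be Lipschitz on $B_s(x_0)$, with $s\ge1$. The field
\[\Phi(x):=-\int_0^1t\,(x-x_0)\times\big(v(x_0+t(x-x_0))-v(x_0)\big)\,dt\]
satisfies $\curl\Phi=v-v(x_0)$. Let $\theta$ be a cutoff in $B_s(x_0)$ with bounded derivatives. Subtracting $\curl(\theta\Phi)=\theta(v-v(x_0))+\nabla\theta\times\Phi$ replaces $v$ by the constant $v(x_0)$ on $\{\theta=1\}$. The gradient of this correction is $O(s^2\|\nabla v\|_\infty)$.

\smallskip\noindent\emph{Truncation.}
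Let $v\in H^1(B_{2R})$, and let $\bar v$ be its mean on the annulus $B_{2R}\setminus B_R$. A cutoff and Bogovskii's operator~\cite[Section~III.3]{Gal} give a divergence-free field $\Tc_Rv\in H^1_0(B_{2R})$, linear in $v$, such that
\[\Tc_Rv=v-\bar v~\text{ in }B_R,\qquad\|\nabla\Tc_Rv\|_{L^2(B_{2R}\setminus B_R)}\lesssim\|\nabla v\|_{L^2(B_{2R}\setminus B_R)}.\]

\smallskip
We now remove the long-range part of the dissipation. Direct computation shows that $\psi=-Ex$ in $B$, that $\D(\psi)$ has mean zero on $\partial B_s$ for $s>1$, and that
\begin{equation}\label{eq:psi}
\Div\big(\D(\psi)+\tfrac52E\one_B\big)=\nabla\varpi\quad\text{in }\R^3,\qquad\varpi:=-\tfrac52\,\frac{x\cdot Ex}{|x|^5}\one_{|x|>1}.
\end{equation}
Fix $\theta\in C_c^\infty(B_2)$ with $\theta=1$ on $B$, and set
\[\Psi:=\curl\big(\theta(\lambda x)\,\alpha(|x|)\,x\times Ex\big),\qquad u^1:=Ax+\sum_i\Psi(\cdot-x_i).\]
Then $\Psi=\psi$ in $B_{1/\lambda}$ and $|\nabla\Psi|\lesssim\kappa$. Let $\mathcal I$ be the union of the spheres. Let $\bar u$ be the divergence-free field, unique up to a constant, such that $\bar u-Ax$ is periodic and
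\[\int_{\T_\gamma}\big(\D(\bar u)+\tfrac52E\one_{\mathcal I}\big):\D(v)=0\qquad\text{for all periodic divergence-free }v.\]

\begin{lem}[One-particle renormalization]\label{lem:one}
Every flow $u$ satisfies
\begin{equation}\label{eq:pol}
2\int_{\T_\gamma}\D(\bar u):\D(u)=\eta_1L^3\dot\gamma(u).
\end{equation}
Moreover, $\fint|\D(\bar u)|^2\lesssim1$ and
\begin{equation}\label{eq:ubar}
\E_\gamma\fint|\nabla(\bar u-u^1)|^2\lesssim\lambda^4,\qquad2\,\E_\gamma\fint|\D(\bar u)|^2=\eta_1-\tfrac52\varphi^2+o(\lambda^2).
\end{equation}
\end{lem}

\begin{proof}
As $\D(u)=0$ in $\mathcal I$, testing the equation for $\bar u$ with $u-\dot\gamma Ax$ gives~\eqref{eq:pol}. The deterministic bound is the energy estimate.

We have $\D(u^1-\bar u)=\sum_i\Xi(\cdot-x_i)$, where $\Xi$ is the orthogonal projection of
\[\D(\Psi)+\tfrac52E\one_B-\theta(\lambda\cdot)\varpi\Id\]
onto symmetrized gradients of periodic divergence-free fields. By~\eqref{eq:psi}, the divergence of this tensor is $O(\lambda^4)$ and is supported in $B_{2/\lambda}$. It is orthogonal to rigid motions, because the tensor is symmetric with compact support. The inequalities of Korn and Poincar\'e give $\|\Xi\|_{L^2}^2\lesssim\lambda^3$. Since $\Xi$ has mean zero, Lemma~\ref{lem:chain}(i) and Korn's identity on the torus yield the first estimate in~\eqref{eq:ubar}.

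For the second, let $Q(r):=\int\D(\Psi)(x):\D(\Psi)(x+r)\,dx$. Then $\int Q=0$ and $\int|Q|\lesssim\lgl^2$. By Lemma~\ref{lem:eq}(i),
\[\E_\gamma\fint|\D(u^1)-E|^2=\lambda Q(0)+\int Q\rho_2=\lambda Q(0)-\lambda^2\int_{B_2}Q+O(\lambda^3\lgl^2).\]
By~\eqref{eq:psi}, $Q(r)=-\frac52\int_{B(r)}E:\D(\psi)+O(\lambda^{3/2})$. Since $\one_B*\one_{B_2}$ is radial and equals $|B|$ on $B$, the properties of $\psi$ give $Q(0)=\frac52|B||E|^2$ and $\int_{B_2}Q=\frac52|B|^2|E|^2$, both up to $O(\lambda^{3/2})$. The above expectation is thus $\frac52(\varphi-\varphi^2)|E|^2+o(\lambda^2)$. Replacing $u^1$ by $\bar u$ changes it by $O(\lambda^{5/2})$.
\end{proof}

\begin{lem}[Two-sphere problem]\label{lem:pair}
The function $J_0$ is integrable, and~\eqref{eq:chi} has a unique solution, which is even. For all $\e>0$ there are $\delta_0\in(0,1)$, $R_0\ge5$ and a smooth odd divergence-free field $W$ on $\R^3$ such that
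\[W=0~\text{ in }B_{2+\delta_0},\qquad W(r)=Ar+2\psi(r)~\text{ for }|r|\ge R_0,\qquad\int_OJ(r,W(r))\,dr\le\bar J+\e.\]
\end{lem}

\begin{proof}
The quantity $\xi\cdot M(r)^{-1}\xi$ is the minimum of $2\int|\D(v)|^2$ over $v\in\Vc$ that are rigid in both spheres and satisfy $[v]_r=\xi$. By Lemma~\ref{lem:lub} and Sobolev's inequality, $M$ is bounded, it is uniformly positive away from $\partial O$, and $r\cdot M(r)r\lesssim|r|-2$ near $\partial O$.

The field $Ar+2\psi(r)$ is the curl of $-\frac13r\times Ar+2\alpha(|r|)\,r\times Er$. A radial cutoff of this potential gives a smooth odd divergence-free $W_1$ that vanishes in $B_3$ and equals $Ar+2\psi(r)$ outside $B_4$. We claim that $J(r,W_1(r))\lesssim\langle r\rangle^{-6}$. For $|r|\ge5$, flatten on each sphere the disturbance created by the other one. For $|r|\le5$, flatten $u_r$ on $B_4$ and use Lemma~\ref{lem:lub}(ii).

By~\eqref{eq:J}, $J_0$ is then integrable and $W_0-W_1$ belongs to the weighted space $L^2(O;M^{-1})$. The Lax--Milgram theorem gives $\chi$, which is even by uniqueness. The field
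\[Y:=W_0-M\nabla\chi-W_1\]
annihilates $\nabla\Hc$, and $\int_OJ(r,W_1+Y)\,dr=\bar J$. It remains to approximate $Y$ in $L^2(O;M^{-1})$ by divergence-free fields in $C_c^\infty(O)$. These can then be made odd, since $Y$ is odd.

By duality and de Rham's theorem, it suffices to show that every gradient $\nabla\zeta$ with $\|\zeta\|_M<\infty$ lies in $\nabla\Hc$. After subtracting a constant from $\zeta$, Hardy's inequality allows us to cut it off at infinity. We then truncate its values, multiply by a logarithmic cutoff near $\partial O$ as in~\eqref{eq:cut}, and mollify.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:low}}
We represent the differential $\eta_1L^3d\gamma-dF_\zeta$ by a stress field and compute its energy.

\step1{A stress field for each pair.}
Let $W_\zeta:=W_0-M\nabla\zeta$, and let $w_r$ be the minimizer for $J(r,W_\zeta(r))$. By~\eqref{eq:J}, it minimizes $\int|\D(w)|^2+\nabla\zeta(r)\cdot[u_r+w]_r$ under the rigidity constraint alone. Therefore
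\[2\int\D(w_r):\D(v)=-\nabla\zeta(r)\cdot[v]_r\qquad\text{for all $v\in\Vc$ rigid in $B(\pm\tfrac r2)$}.\]
Choose $R_1$ such that $\zeta$ is supported in $B_{R_1}$, and let $R_2\ge R_1+2$. For $|r|\le R_1$, Riesz's theorem gives a matrix field $\tau_r$ supported in $B_{2R_2}$ with
\[\int\D(w_r):\D(\Tc_{R_2}v)=\int\tau_r:\nabla v\qquad\text{for all divergence-free }v\in H^1(B_{2R_2}).\]
We can take $\tau_r=\D(w_r)$ in $B_{R_2}$, with the $L^2$ norm of $\tau_r$ on the annulus controlled by that of $\D(w_r)$. The field $\tau_r$ need not be symmetric, as the forces $\pm\nabla\zeta(r)$ exert a torque. By dominated convergence,
\begin{equation}\label{eq:taulim}
\int_{2<|r|\le R_1}\|\tau_r-\D(w_r)\|_{L^2(\R^3)}^2\,dr\to0\qquad\text{as }R_2\uparrow\infty.
\end{equation}
If $v$ is rigid in both spheres, then so is $\Tc_{R_2}v$, and
\begin{equation}\label{eq:tau}
2\int\tau_r:\nabla v=-\nabla\zeta(r)\cdot[v]_r.
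\end{equation}

\step2{Superposition.}
Let $\tau$ be the sum of $\tau_{x_i-x_j}(\cdot-m_{ij})$ over pairs $i<j$ with $|x_i-x_j|\le R_1$. By~\eqref{eq:tau}, $dF_\zeta(u)=-2\int\tau:\nabla u$ for every flow $u$.

Consider all divergence-free fields $v$ such that $v-cAx$ is periodic for some $c\in\R$. As $A^2=0$, they satisfy $\int\nabla v:(\nabla v)^T=0$. The symmetric and skew parts of $\nabla v$ thus have the same $L^2$ norm. So there is a field $\tilde u$ in this space such that, for all such $v$,
\[\int\D(\tilde u):\D(v)=\int\tau:\nabla v,\qquad\|\D(\tilde u)\|_{L^2}\le\|\tau^{\rm sym}\|_{L^2}+\|\tau^{\rm skew}\|_{L^2}.\]
By~\eqref{eq:pol}, the value of $\eta_1L^3d\gamma-dF_\zeta$ on a flow $u$ is $2\int\D(\bar u+\tilde u):\D(u)$. Hence
\begin{equation}\label{eq:three}
\big|\eta_1L^3d\gamma-dF_\zeta\big|^2\le2\int|\D(\bar u)|^2+4\int\tau:\nabla\bar u+2\int|\D(\tilde u)|^2.
\end{equation}

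We take expectations using Lemma~\ref{lem:eq}(i). In the middle term, \eqref{eq:ubar} allows us to replace $\bar u$ by $u^1$, with an error $O(\lambda^3)$ per unit volume. In the last two terms, the contributions involving three or more particles are $O(\lambda^3\lgl)$ per unit volume, at fixed $R_1,R_2$. Set $j:=\int_{2<|r|\le R_1}J(r,W_\zeta(r))\,dr$. Using~\eqref{eq:taulim}, and~\eqref{eq:tau} with $v=u_r+w_r$, we find
\begin{gather*}
\E_\gamma\fint|\D(\tilde u)|^2\le\tfrac12\lambda^2j,\\
\E_\gamma\fint\tau:\nabla\bar u=\tfrac12\lambda^2\int_{2<|r|\le R_1}\Big(\int\tau_r:\nabla u_r\Big)dr=-\tfrac12\lambda^2\Big(j+\tfrac12\int_O\nabla\zeta\cdot W_\zeta\Big),
\end{gather*}
both up to errors $o(\lambda^2)+\epsilon\lambda^2$, where $\epsilon\to0$ as $R_2\uparrow\infty$. Up to such errors, the expectation of~\eqref{eq:three} per unit volume is therefore at most
\[\eta_1-\tfrac52\varphi^2-\lambda^2\Big(j+\int_O\nabla\zeta\cdot W_\zeta\Big).\]
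By~\eqref{eq:J} and~\eqref{eq:chi}, the last bracket tends, as $R_1\uparrow\infty$, to
\[\int_OJ_0+\int_O\nabla\zeta\cdot M\nabla\chi-\tfrac12\|\zeta\|_M^2=\bar J-\tfrac12\|\chi-\zeta\|_M^2.\]
Since $\frac52\varphi^2+\lambda^2\bar J=b\varphi^2$, the proof is complete.\qed

\subsection{Proof of Proposition~\ref{prop:up}}
Fix $\e>0$ and take $W,\delta_0,R_0$ from Lemma~\ref{lem:pair}. Let $R_1>R_0$, $R_2\ge R_1+2$ and $R_3:=10R_2$. Unless stated otherwise, constants may depend on these choices. We construct particle velocities in Step~1, estimate their divergence in Step~2, and realize them by a flow in Step~3. Steps~4 and~5 turn this into a bound on the viscosity.

\step1{Particle velocities.}
Set $p(r):=\frac12(W(r)-Ar)$ for $|r|\le R_1$ and $p(r):=\Psi(r)$ for $|r|>R_1$. For small $\lambda$, the field $p$ is smooth, odd and divergence-free, with $|\nabla p|\lesssim\kappa$. The pairwise ansatz for the velocities is
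\[V_i:=Ax_i+\sum_{k\ne i}p(x_i-x_k).\]
It must be corrected, because a third particle can push two touching spheres into each other. Call \emph{tight cluster} a connected component of the graph $\{\delta_{ij}<\delta_0\}$. On a tight cluster $\Cc$ with $n\le\sqrt L$ particles, lifted to $\R^3$, let $(U_i)_{i\in\Cc}$ minimize
\[\sum_{i\in\Cc}|U_i-V_i|^2+\sum_{i<j\in\Cc}c(\delta_{ij})|U_i-U_j|^2,\qquad c(\delta):=\big(\tfrac1\delta-\tfrac1{\delta_0}\big)_+.\]
Equivalently, $U=\Pi V$ with $\Pi:=(\Id+\sum_{i<j}c(\delta_{ij})\,\mathsf b_{ij}\otimes\mathsf b_{ij})^{-1}$, where $\mathsf b_{ij}\in\R^\Cc$ is the difference of the $i$th and $j$th basis vectors.

Let $o_\Cc:=\max_{i,j\in\Cc}|V_i-V_j|$. By the maximum principle, $\Pi$ is a stochastic matrix, so $|U_i-V_i|\le o_\Cc$ and $|U_i-U_j|\le o_\Cc$. Summing the Euler--Lagrange equation over a superlevel set of one coordinate of $U$ gives $c(\delta_{ij})|U_i-U_j|\lesssim n\,o_\Cc$. As $1+c(\delta)\ge\delta_0/\delta$, we conclude that
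\begin{equation}\label{eq:U}
|U_i-V_i|\le o_\Cc,\qquad|U_i-U_j|\lesssim n\,\delta_{ij}\,o_\Cc\qquad\text{for }i,j\in\Cc.
\end{equation}

The field $U$ is locally Lipschitz in the state, also where clusters merge. Since $\Div_{x_i}V_j=0$ for all $i,j$, only the derivative of $\Pi$ contributes to its divergence:
\[s_\Cc:=\sum_{i\in\Cc}\Div_{x_i}U_i=\sum_{i<j\in\Cc}\one_{\delta_{ij}<\delta_0}\,\delta_{ij}^{-2}\,(\mathsf b_{ij}\cdot\Pi\mathsf b_{ij})\,(U_i-U_j)\cdot n_{ij}.\]
We have $0\le\mathsf b_{ij}\cdot\Pi\mathsf b_{ij}\le\min\{2,1/c(\delta_{ij})\}\lesssim\delta_{ij}$. By~\eqref{eq:U}, $|s_\Cc|\lesssim n^2o_\Cc$. Moreover, $s_\Cc$ is linear in $V$, with coefficients that depend only on the positions in $\Cc$. It can thus be written as
\begin{equation}\label{eq:sC}
s_\Cc=s^0(\Cc)+\sum_{k\notin\Cc}s^1(\Cc;x_k),\qquad|s^0(\Cc)|\lesssim n^C\one_{n\ge3},\qquad|s^1(\Cc;x)|\lesssim n^C\kappa(x-x_\Cc),
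\end{equation}
where $x_\Cc$ is any particle of $\Cc$. Here $s_\Cc=0$ for $n=1$. For $n=2$ the term $s^0$ vanishes, because $Ar+2p(r)=W(r)=0$ for a tight pair.

\step2{Estimate of the divergence.}
Let $S_n$ be the sum of $s_\Cc$ over tight clusters of size $n$, and let $S:=\sum_{2\le n\le\sqrt L}S_n$. We claim that, for small $\lambda$ and all bounded smooth symmetric $G$,
\begin{equation}\label{eq:S}
|\Cov_\gamma(S,G)|\le\lambda^{\frac{25}{24}}L^{\frac32}\Nc(G).
\end{equation}

The function $S_n$ makes sense for any number of particles. Let $\nabla^yS_n$ be its change when a particle is added at a free point $y$. A bounded number of clusters are created or destroyed, all within distance $3$ of $y$. For every other cluster, $s_\Cc$ changes by $s^1(\Cc;y)$. By~\eqref{eq:sC},
\[|\nabla^yS_n|\lesssim K_n:=n^C\lgl.\]
After increasing the exponent $C$, we also have $|\nabla^z\nabla^yS_n|\lesssim K_n\kappa(y-z)$. For $|y-z|\le10n$ this follows from the previous bound. For $|y-z|>10n$, the only terms that survive are $s^1(\Cc;z)$ for the clusters created or destroyed by $y$, and the same with $y$ and $z$ exchanged. A relocation is a removal followed by an insertion, so $[S_n]_1\lesssim K_n$ and $|\Delta S_n|\lesssim K_n\Sigma\kappa$.

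Every nonzero term of $\nabla^yS_n$ involves at least $\max\{2,n-1\}$ particles other than $y$. For $n=2$ this is because $s^0=0$. Lemma~\ref{lem:eq}(i) and~\eqref{eq:sC} thus give
\[\E_\nu\big[\one_\omega(y)|\nabla^yS_n|\big]\lesssim K_n(C\lambda)^{\max\{2,n-1\}},\]
and Lemma~\ref{lem:chain}(i) yields $\Var_\gamma S_n\lesssim K_n^2(C\lambda)^{\max\{2,n-1\}}N$. We apply Proposition~\ref{prop:H-1} to each $S_n$ and sum over $n$:
\[|\Cov_\gamma(S,G)|\lesssim\lgl^2\lambda^{\frac13+\frac14}N^{\frac12}\Nc(G)=\lgl^2\lambda^{\frac{13}{12}}L^{\frac32}\Nc(G).\]
This proves~\eqref{eq:S}. What matters is that the exponent of $\lambda$ exceeds $1$.

\step3{Construction of the flow.}
Let $\mathcal G$ be the event that no $R_3$-cluster has more than $\sqrt L$ particles. We claim that, for suitable $R_1,R_2$, there is on $\mathcal G$ a flow $u^0$ with $\dot\gamma=1$, $u^0(x_i)=U_i$, and
\begin{equation}\label{eq:u0}
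2\,\E_\gamma\Big[\one_{\mathcal G}\fint|\D(u^0-u^1)|^2\Big]\le\lambda^2(\bar J+2\e)+o(\lambda^2).
\end{equation}
We modify $u^1$ near each $R_3$-cluster, on disjoint sets. The \emph{cost} of a modification $w$ is $\int|\D(w)|^2$. Put $e_i:=\sum_{k:|x_k-x_i|>R_1}\kappa(x_k-x_i)$.

\smallskip
(a) \emph{The cluster is one particle, or two at distance $>R_1$.} Flatten $\sum_{k\ne i}\Psi(\cdot-x_k)$ on $B(x_i)$, within $B_2(x_i)$. The field becomes rigid there, with velocity $V_i=U_i$. The cost is at most $Ce_i^2$, with $C$ absolute. By Lemma~\ref{lem:eq}(i), the expected cost per unit volume is at most $C\lambda^2R_1^{-3}+C\lambda^3\lgl^2$.

\smallskip
(b) \emph{The cluster is a pair with $r:=x_i-x_j$, $|r|\le R_1$.} Let $w_r$ be the minimizer for $J(r,W(r))$. It is odd by uniqueness, so $\Tc_{R_2}w_r=w_r$ in $B_{R_2}$. Add $(\Tc_{R_2}w_r)(\cdot-m_{ij})$. The expected cost of these terms per unit volume is at most
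\[\tfrac12\lambda^2(1+C\lambda)\int_{2<|r|\le R_1}\|\D(\Tc_{R_2}w_r)\|_{L^2}^2\,dr.\]
As $R_2\uparrow\infty$, this integral converges to a limit that is at most $\bar J+\e$.

Next, flatten $v:=\sum_{k\ne i,j}\Psi(\cdot-x_k)$ on both spheres to the value $v(m_{ij})$. The spheres are now rigid, with velocities $Am_{ij}\pm\frac12W(r)+v(m_{ij})$. These differ from $V_i,V_j$ by $O(e_i)$. For a tight pair, $W(r)=0$ and $o_\Cc\lesssim e_i$. In all cases, by~\eqref{eq:U}, the remaining velocity errors are $O(e_i)$ and their difference is $O(\delta_{ij}e_i)$. We remove them by Lemma~\ref{lem:lub}(ii). These last two modifications cost $O(e_i^2)$. Since $e_i$ involves a third particle, their expected cost per unit volume is $O(\lambda^3)$.

\smallskip
(c) \emph{The cluster has $n\ge3$ particles.} We have $|\nabla u^1|\lesssim\lgl$ and $|V_i-u^1(x_i)|\lesssim1$. Flatten $u^1$ to a single constant on all spheres of the cluster, within $\bigcup_iB_2(x_i)$. Then impose the velocities $U_i$ by Lemma~\ref{lem:lub}(ii). By~\eqref{eq:U}, the cost is $\lesssim n^C\lgl^2$, whatever the gaps. The expected cost per unit volume is $\lesssim\sum_{n\ge3}n^C(C\lambda)^n\lgl^2=o(\lambda^2)$.

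\smallskip
Choosing first $R_1$ and then $R_2$ large, we obtain~\eqref{eq:u0} by the triangle inequality.

\step4{Transport of averages.}
Let $s_*$ be the least $s$ for which some $s$-connected set has more than $\sqrt L$ particles. Put $\vartheta:=\min\{1,(s_*-R_3)_+\}$ and $\hat\vartheta:=\vartheta/\E_\gamma\vartheta$. The function $\vartheta$ is Lipschitz and vanishes outside $\mathcal G$, and $\mu_\gamma[\vartheta\ne1]=O(L^{-\infty})$ by Lemma~\ref{lem:eq}(i).

Let $H$ be a smooth symmetric function of $(\gamma,X)$, with $\gamma\in\R$ now. Assume that $|H|\le2L^3$ and that the derivatives of $H$ are bounded. The divergence theorem for the vector field $(1,U)$ gives
\[\frac d{d\gamma}\int_{\Omega_\gamma}\vartheta H\,dX=\int_{\Omega_\gamma}\big(\vartheta\,dH(u^0)+H\,d\vartheta(u^0)+\vartheta HS\big)\,dX.\]
There is no boundary term. Indeed, by~\eqref{eq:U}, the derivative along $(1,U)$ of the cutoff $\prod_{i<j}\min\{1,\delta_{ij}/t\}$ stays bounded and tends to $0$ pointwise as $t\downarrow0$.

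We use this identity for $H$ and for the constant $1$, and we note that $|S|+|d\vartheta(u^0)|\le L^C$. This yields
\[\frac d{d\gamma}\E_\gamma[\hat\vartheta H]=\E_\gamma[dH(\hat\vartheta u^0)]+\Cov_\gamma(S,H)+O(L^{-\infty}),\]
with an error that is uniform in $H$. Let $u'$ be the deterministic positive multiple of the field $v_X$ in~\eqref{eq:riesz}, associated with $H(\gamma,\cdot)$, for which $2\,\E_\gamma\int|\D(u')|^2=\lambda^{25/12}L^3$. We take $u'=0$ if $|dH|_0$ vanishes identically. By~\eqref{eq:S},
\[\Cov_\gamma(S,H)\le\E_\gamma[dH(u')]+O(L^{-5}).\]
The flow $u:=\hat\vartheta u^0+u'$ has $\dot\gamma=\hat\vartheta$, and~\eqref{eq:pol} gives
\[2\fint|\D(u)|^2=\hat\vartheta^2\Big(2\eta_1-2\fint|\D(\bar u)|^2\Big)+2\fint\big|\D\big(\hat\vartheta(u^0-\bar u)+u'\big)\big|^2.\]
Using~\eqref{eq:ubar} and~\eqref{eq:u0}, and since $\lambda^{25/12}=o(\lambda^2)$, we get
\[2\,\E_\gamma\fint|\D(u)|^2\le\bar\eta:=\eta_1+b\varphi^2+2\e\lambda^2+o(\lambda^2),\]
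where $\bar\eta$ can be taken independent of $\gamma$ and $H$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:transport}
\frac d{d\gamma}\E_\gamma[\hat\vartheta H]\le\big(\bar\eta L^3\,\E_\gamma|dH|^2\big)^{\frac12}+O(L^{-5}).
\end{equation}

\step5{Conclusion.}
By density and convexity, the minimum in~\eqref{eq:var} is approached by symmetric $g\in C_c^\infty(\Omega)$ with $L^3\E|d\gamma+dg|^2\le2$. Take such a $g$. By Lemma~\ref{lem:eq}(ii), the law of $\gamma$ under $\Pm$ has density $1+O(L^{-\infty})$. So there is $\gamma_0$ with $\E_{\gamma_0}|d\gamma+dg|^2\le1$.

Let $G:=\gamma+g-c_0$, where $c_0$ is a median of $\gamma+g$ under $\mu_{\gamma_0}$. Let $H:=\phi(G)$, where $\phi$ is smooth, $0\le\phi'\le1$, $|\phi|\le2L^3$, and $\phi(t)=t$ for $|t|\le L^3$. By~\eqref{eq:weakP}, $\Var_{\gamma_0}H\lesssim L^{11/2}$. Since $0$ is a median of $H$, Chebyshev's inequality gives $\mu_{\gamma_0}[|G|>L^3-1]\lesssim L^{-1/2}$. Now $G$ increases by exactly $1$ over a period, so
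\[\E_{\gamma_0+1}[\hat\vartheta H]-\E_{\gamma_0}[\hat\vartheta H]=\E_{\gamma_0}\big[\hat\vartheta\,(\phi(G+1)-\phi(G))\big]\ge1-CL^{-\frac12}.\]
We integrate~\eqref{eq:transport} over $[\gamma_0,\gamma_0+1]$ and use $|dH|\le|d\gamma+dg|$. This gives
\[1-CL^{-\frac12}\le\bar\eta L^3\,\E|d\gamma+dg|^2.\]
Taking the infimum over $g$, we find $(1-CL^{-1/2})\,\eta_N\le\bar\eta$. As $\e$ was arbitrary, the proposition follows.\qed

\section{Conclusion: proof of the main results}\label{sec:concl}

\subsection{Proof of Theorem~\ref{th:main}}
For even $\zeta\in C_c^\infty(O)$, use $g_\zeta:=-F_\zeta/(\eta_1L^3)$ as a trial function in~\eqref{eq:var}. Proposition~\ref{prop:low} gives
\begin{equation}\label{eq:trial}
\frac1{\eta_N}\le L^3\,\E|d\gamma+dg_\zeta|^2\le\frac1{\eta_1+b\varphi^2}+\tfrac12\lambda^2\|\chi-\zeta\|_M^2+o(\lambda^2).
\end{equation}
Since $\|\chi-\zeta\|_M$ can be made arbitrarily small, $\eta_N\ge\eta_1+b\varphi^2-o(\lambda^2)$. Proposition~\ref{prop:up} is the reverse inequality.\qed

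\subsection{Proof of Theorem~\ref{th:micro}}
By the minimality of $g_*$, by~\eqref{eq:trial} and by Theorem~\ref{th:main},
\begin{equation}\label{eq:close}
L^3\,\E|d(g_*-g_\zeta)|^2=L^3\,\E|d\gamma+dg_\zeta|^2-\frac1{\eta_N}\le\tfrac12\lambda^2\|\chi-\zeta\|_M^2+o(\lambda^2).
\end{equation}
This is~(i) with $F_\zeta/\eta_1$ in place of $F_\zeta$. Comparing with the case $\zeta=0$ shows that $\E|dF_\zeta|^2\le C_\zeta\lambda^2L^3$. The factor $\eta_1=1+O(\lambda)$ can therefore be dropped.

For~(ii) we follow the usual proof of the Einstein relation~\cite{LR}. Expectations now refer to the stationary reversible process with $\sigma=0$. The increment $M_t^*$ of $\gamma+g_*$ over $[0,t]$ is a martingale with variance $2t/(L^3\eta_N)$. It is orthogonal to $g_*(q_0)$, and by time reversal also to $g_*(q_t)$.

Let $M_t$ be the martingale part of $\gamma_t-\gamma_0$. Girsanov's formula gives $\Gamma_N(t)=\frac12L^3\E[(\gamma_t-\gamma_0)M_t]$. Under time reversal, $\gamma_t-\gamma_0$ is odd and $\gamma_t-\gamma_0-M_t$ is even. Hence
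\[\Gamma_N(t)=\tfrac12L^3\,\E(\gamma_t-\gamma_0)^2=\frac t{\eta_N}+\tfrac12L^3\,\E\big(g_*(q_t)-g_*(q_0)\big)^2.\]
Every $g\in H^1$ satisfies $\E(g(q_t)-g(q_0))^2\le\min\{2t\,\E|dg|^2,4\Var g\}$. Therefore
\[0\le\frac{\Gamma_N(t)}t-\frac1{\eta_N}\le2L^3\,\E|d(g_*-g_\zeta)|^2+\frac4tL^3\Var g_\zeta.\]
By Lemma~\ref{lem:chain}(i), $\Var_\gamma F_\zeta\le C_\zeta\lambda^2L^3$. By Lemma~\ref{lem:eq}(ii), $\E_\gamma F_\zeta$ is constant in $\gamma$ up to $O(L^{-\infty})$. So $L^3\Var g_\zeta\le C_\zeta\lambda^2$. We conclude by~\eqref{eq:close}, choosing first $\zeta$ and then $t_\e$ and $\varphi_\e$.\qed

\subsection{Remaining questions}
Theorem~\ref{th:main} confines all limit points of $\eta_N(\varphi)$ to an interval of length $o(\varphi^2)$. We do not prove that $\eta_N(\varphi)$ converges as $N\uparrow\infty$, and we do not quantify the error term. Theorem~\ref{th:steady} holds at every stress, but our estimates are uniform in $N$ only for the linear response. The steady rheology of large systems at fixed $\sigma\ne0$, and that of non-Brownian spheres, are not addressed here.

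\appendix
\section{Lubrication estimates}\label{app}
We prove the two items of Lemma~\ref{lem:lub}.

\step1{Proof of~(i).}
We follow the flux argument of~\cite{Sta}. Write $\delta:=\delta_{ij}$ and $\dot\delta:=(u(x_i)-u(x_j))\cdot n_{ij}$. Subtracting a rigid motion does not change $\dot\delta$, so we may assume $u=0$ in $B(x_j)$. Korn's inequality then bounds $\nabla u$ by $\D(u)$ in $L^2(B_4(m_{ij}))$.

For $s<\frac12\sqrt\delta$, let $\Sigma_s$ be the part between the spheres of the cylinder of radius $s$ around their axis. Its height is at most $2\delta$. By incompressibility,
\[\pi s^2|\dot\delta|\le\int_{\Sigma_s}|u|\le2\delta\int_{\Sigma_s}|\nabla u|.\]
The union of the $\Sigma_s$ has volume $O(\delta^2)$. Integrating in $s$, we get $\delta^{3/2}|\dot\delta|\lesssim\delta^2\|\nabla u\|_{L^2(B_4(m_{ij}))}$, as required.

\step2{Proof of~(ii).}
We take $u:=\dot\gamma Ax+\curl\sum_i\theta_i\Phi_i$, with cutoffs $\theta_i$ and potentials $\Phi_i$ chosen as follows.

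Let $d_i:=|x-x_i|-1$. No point is within distance $0.15$ of three spheres, since $2/\sqrt3>1.15$. Let $\Theta$ be smooth, with $\Theta=0$ on $[0,\frac14]$ and $\Theta(t)+\Theta(1-t)=1$. Let $\Theta_0$ be smooth, equal to $1$ on $[0,\frac1{100}]$ and to $0$ on $[\frac1{50},\infty)$. In the fluid, set
\[\theta_i:=\Theta_0(d_i)\prod_{j\ne i}\Theta\Big(\frac{d_j}{d_i+d_j}\Big).\]
This extends smoothly by $1$ in $B(x_i)$ and by $0$ in the other spheres.

Define the neck between $i$ and $j$ as the part of the fluid where $t:=d_i+d_j<\frac1{100}$. Outside the necks, the $\theta_i$ have bounded derivatives. In this neck, $\theta_i+\theta_j=1$, the other cutoffs vanish, and $|\nabla^k\theta_i|\lesssim t^{-k}$. With $z:=x-m_{ij}$ and $n:=n_{ij}$, elementary geometry gives
\[t\ge\delta_{ij},\qquad|z|^2\le t+\tfrac12t^2,\qquad|z\cdot n|\lesssim t,\]
and the part of the neck where $t\le s$ has volume $O(s^2)$.

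Let $v_i:=U_i-\dot\gamma Ax$. We choose $\Phi_i$ on $B_2(x_i)$ such that $\curl\Phi_i=v_i$, $\|\Phi_i\|_{C^2}\lesssim|v_i(x_i)|+|\dot\gamma|$, and, in each neck adjacent to $i$,
\[\Phi_i=\tfrac12\big(v_i(m_{ij})\cdot n\big)\,n\times z+(z\cdot n)\,v_i(m_{ij})\times n+\tfrac13\dot\gamma\,z\times Az.\]
This is possible because the right-hand side has curl $v_i$, so it differs from a fixed polynomial potential by a gradient. The corresponding scalar functions can be cut off separately, since the midpoints $m_{ij}$ for different $j$ are at distance at least $1$.

The field $u$ equals $U_i$ in $B(x_i)$ and has the stated support. Its dissipation outside the necks is bounded by the first two terms of the estimate. In a neck,
\[\sum_k\theta_k\Phi_k=\Phi_j+\theta_i\big(\tfrac12(U_{ij}\cdot n)\,n\times z+(z\cdot n)\,U_{ij}\times n\big).\]
The second derivatives of the last term are $O(|U_{ij}\cdot n|\,t^{-3/2}+|U_{ij}|\,t^{-1})$. Over the neck, $\int t^{-3}\lesssim1/\delta_{ij}$ and $\int t^{-2}\lesssim\log(2/\delta_{ij})$. This proves~(ii).\qed

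\end{document}
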